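\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\mK}{\mathbb{K}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Congruence towers, irreducible representations\\ and mod $p$ Betti numbers\\ for linear groups in characteristic $p$}
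\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated linear group over a field of characteristic $p$. We prove that the normalised ranks of a matrix over the mod $p$ group algebra of $\Gamma$ have the same limit along all congruence towers of $\Gamma$. This solves the mod $p$ approximation problem for Betti numbers within this class of towers. The same limit describes the ranks on irreducible representations of an ambient semisimple group as their dimension grows, and on Weyl modules. For cocompact lattices in $\SL_n(\mF_q((t)))$ we show that the limiting Betti numbers vanish outside the top degree.
\end{abstract}

\section{Introduction}

The cohomology of a finitely generated linear group $\Gamma$ can seldom be computed exactly. One therefore asks how it grows, either along a chain of subgroups of finite index or along a sequence of coefficient modules. In {\em characteristic zero} the first question has a complete answer. L\"uck proved in \cite{Lu94} that normalised Betti numbers along any residual chain converge to the $L^2$-Betti numbers, and Jaikin-Zapirain extended this in \cite{Ja19} to ranks of arbitrary matrices over the complex group algebra. On the second question, Fu obtained in \cite{Fu} sharp bounds for the cohomology of Bianchi groups as the weight grows. Guerrero S\'anchez and Souza conjectured in \cite{GS} that the irreducible representations of a complex semisimple group approximate the $L^2$-Betti numbers of its subgroups, and they proved this for products of copies of $\SL_2$.

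In {\em characteristic $p$} there is no von Neumann algebra to supply a candidate for the limit. The approximation problem asks whether normalised mod $p$ Betti numbers converge along a residual chain, and whether the limit is independent of the chain, see the surveys \cite{JaS,LuS}. Convergence along chains with $p$-group quotients was proved by Bergeron, Linnell, L\"uck and Sauer in \cite{BLLS}, but their argument does not compare unrelated chains. Independence has been established under structural assumptions on the group. Examples are amenable groups \cite{LLS}, right-angled Artin groups \cite{AOS} and the groups covered by the vanishing theorems of \cite{ABFG}.

Here we treat all finitely generated groups which are linear in characteristic $p$. Such a group lies in $\GL_n(R)$ for a finitely generated domain $R$ over $\mF_p$. Each proper ideal $J$ of finite index in $R$ gives a tower of principal congruence subgroups $\Gamma(J^j)$. Different maximal ideals lead, in general, to unrelated completions of $\Gamma$. Our first main result, Theorem~\ref{thmtower}, is that the normalised ranks of any matrix over the mod $p$ group algebra nevertheless have the same limit along all of these towers. In particular, for $\Gamma$ of type $FP_{i+1}$ the number
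\[
\beta_i(\Gamma)=\lim_{j\to\infty}\frac{\dim H^i(\Gamma(J^j),\mF_p)}{[\Gamma:\Gamma(J^j)]}
\]
depends neither on $J$ nor on $R$.

We deduce this from a description of the limit in which no ideal occurs. Suppose that $\Gamma$ lies in a simply connected semisimple group $G$. The statement of \cite{GS} becomes false if it is transferred literally to characteristic $p$, because of Frobenius twists. Our second main result, Theorem~\ref{thmweight}, is that it holds once growth of the highest weight is replaced by growth of the dimension. For instance, if $G$ is almost simple and has no non-trivial central elements, then
\[
\frac{\dim H^i(\Gamma,L)}{\dim L}\longrightarrow \beta_i(\Gamma)\qquad\text{as }\dim L\to\infty,
\]
where $L$ runs over the irreducible rational $G$-modules. In general there is one limit for each central character, and their mean is $\beta_i(\Gamma)$. The theorem also applies to Weyl modules and their duals. Their highest weights may stay on walls of the dominant chamber, so symmetric powers are included.

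The methods of \cite{Fu,GS} rest on the fact that the Iwasawa algebra of a uniform $p$-adic group is a noetherian domain. For open compact subgroups of $G(\mF_q((t)))$ the completed group algebra is neither noetherian nor a domain, so other tools are needed. We bound ranks from above by means of the product formula in a function field. This is a version of the determinant estimate in \cite{Lu94}; the idea of comparing twisted and untwisted ranks by reduction modulo an ideal is taken from work of Boschheidgen and Jaikin-Zapirain \cite{BJ} in characteristic zero. We bound ranks from below by constructing lattices in simple modules whose reductions are almost entirely induced from a deep congruence subgroup. The construction combines Steinberg's tensor product theorem with the different scales of widely spaced Frobenius twists. It is a non-archimedean relative of the result of Bryant and Kov\'acs \cite{BK} on free summands in tensor products of modules over a finite group.

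We also compute the numbers $\beta_i(\Gamma)$ for cocompact lattices in $\SL_n(\mF_q((t)))$. They vanish for $i\neq n-1$, which is an asymptotic mod $p$ form of Garland's theorem \cite{Ga}. All our results concern a fixed linear representation of $\Gamma$. We make no claim about residual chains which do not arise from it, and we obtain no rate of convergence in the two main theorems.

The material is arranged in the following way. Section~\ref{secpre} fixes notation and collects elementary facts on ranks and valuations. Section~\ref{sectwist} contains the upper bound. In Section~\ref{secgen} we define generic sequences of modules and give examples. The lattices and the lower bound are obtained in Section~\ref{seclat}. The two main theorems are proved in Sections~\ref{sectower} and~\ref{secweight}. Section~\ref{secSL} deals with cocompact lattices.

\section{Preliminaries}
\label{secpre}

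We fix a prime $p$ and an algebraically closed field $\Omega$ of characteristic $p$. The letter $F$ denotes an arbitrary field of characteristic $p$. Representations are finite dimensional.

Let $\Gamma$ be a group and $V\neq0$ a $\Gamma$-module over $F$. An $a\times b$ matrix $A$ over $F[\Gamma]$ defines a linear map $V^b\to V^a$. Its rank divided by $\dim V$ is denoted by $\rk_V(A)$. This number is unchanged by field extension. For a normal subgroup $N$ of finite index we write $\rk_{\Gamma/N}$ for $\rk_{F[\Gamma/N]}$. Given a $\Gamma$-module $U$ with a basis, we let $A\otimes U$ be the matrix obtained from $A$ by replacing each $\gamma\in\Gamma$ with the block $U(\gamma)\gamma$. Then
\begin{equation}\label{eqtensor}
\rk_V(A\otimes U)=\dim U\cdot \rk_{U\otimes V}(A).
\end{equation}

\begin{lemma}\label{lembasic}
(i) If $V$ has a filtration with subquotients $V_1,\dots,V_h$, then
\[\dim V\cdot\rk_V(A)\ \ge\ \sum_i\dim V_i\cdot\rk_{V_i}(A).\]

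(ii) Let $\cO$ be a discrete valuation ring with uniformiser $\pi$ and fraction field $F$. If $A$ is a matrix over $\cO[\Gamma]$ with reduction $\ol{A}$, and $M\subset V$ is a $\Gamma$-stable lattice, then $\rk_V(A)\ge\rk_{M/\pi M}(\ol{A})$.

(iii) If $N$ acts trivially on $U$, then $\rk_{U\otimes F[\Gamma/N]}=\rk_{\Gamma/N}$.

(iv) If $N'\subset N$ are normal of finite index in $\Gamma$ and $N/N'$ is a $p$-group, then
\[\rk_{V\otimes F[\Gamma/N']}(A)\ \ge\ \rk_{V\otimes F[\Gamma/N]}(A).\]
\end{lemma}

\begin{proof}
Part (i) is the rank inequality for block triangular matrices, and (ii) follows by looking at minors. In (iii) the module $U\otimes F[\Gamma/N]$ is free over $F[\Gamma/N]$. In (iv) all composition factors of $F[N/N']$ are trivial. Hence $F[\Gamma/N']$ is filtered by copies of $F[\Gamma/N]$, and (i) applies.
\end{proof}

A {\em $p$-tower} is a chain $N_1\supset N_2\supset\cdots$ of normal subgroups of finite index such that every $N_1/N_j$ is a $p$-group. By Lemma~\ref{lembasic}(iv) the bounded sequence $\rk_{\Gamma/N_j}(A)$ is non-decreasing and thus convergent, as observed in \cite{BLLS}. For the same reason cofinal $p$-towers give the same limit.

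From now on $\Gamma$ is a finitely generated subgroup of $\GL_n(\Omega)$, and $K\subset\Omega$ is a finitely generated field with $\Gamma\subset \GL_n(K)$. For a discrete valuation $w$ of $K$ with value group $\mZ$, we write $\cO$, $\pi$ and $\kappa$ for its ring, a uniformiser and its residue field.

\begin{definition}
The valuation $w$ is {\em admissible} if
\begin{itemize}
\item it is trivial on a subfield $K_0$ over which $K$ has transcendence degree one, and
\item $\Gamma$ lies in $\GL_n(\cO)$ and has finite image in $\GL_n(\kappa)$.
\end{itemize}
We then denote the kernel of $\Gamma\to\GL_n(\cO/\pi^j)$ by $\Gamma_j=\Gamma_j(w)$.
\end{definition}

The group $\Gamma_1/\Gamma_j$ is finitely generated, nilpotent and of $p$-power exponent, so it is a finite $p$-group. The $\Gamma_j$ therefore form a $p$-tower with trivial intersection. For a matrix $A$ over $F[\Gamma]$ we set
\[
\rk_w(A)=\lim_{j\to\infty}\rk_{\Gamma/\Gamma_j}(A)=\sup_{j\ge1}\rk_{\Gamma/\Gamma_j}(A).
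\]
Recall that $w$ is called {\em divisorial} if the transcendence degree of $\kappa$ over $\mF_p$ is one less than that of $K$.

\begin{lemma}\label{lemval}
(i) An admissible valuation $w$ extends, up to scaling, to an admissible valuation $w'$ of any larger finitely generated field. We have $\Gamma_j(w)=\Gamma_{ej}(w')$ for some $e\ge1$, and hence $\rk_w=\rk_{w'}$.

(ii) Let $R$ be a finitely generated ring with fraction field $K$ and $\Gamma\subset\GL_n(R)$. A divisorial valuation which is non-negative on $R$ and positive on a maximal ideal of $R$ is admissible. If $K$ is infinite, this applies to the order of vanishing at any regular maximal ideal.
\end{lemma}

\begin{proof}
For (i), choose a transcendence basis $y$ of the larger field over $K$. The Gauss extension of $w$ to $K(y)$ is trivial on $K_0(y)$, and we extend it further to the remaining finite extension. For (ii), let $K_0$ be generated by lifts of a transcendence basis of $\kappa$. The image of $R$ in $\kappa$ is a finite field, which gives the second condition.
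\end{proof}

In particular, admissible valuations exist once $K$ is taken to be infinite.

Throughout, $G\subset\GL_n(\Omega)$ is a closed, simply connected semisimple subgroup, with almost simple factors $G_1,\dots,G_l$. Its group $Z$ of central elements is finite of order prime to $p$. For a character $\chi$ of $Z$ we have the idempotent $e_\chi=|Z|^{-1}\sum_{z\in Z}\chi(z)^{-1}z$. A simple rational $G$-module $L$ is an outer tensor product of simple $G_a$-modules $L_a$, and we put
\[d(L)=\min_a\,\dim L_a.\]
The Frobenius twist $U^{(r)}$ of a module $U$ is obtained by raising all matrix entries to the power $p^r$. Steinberg's theorem, see II.3.17 in \cite{Jan}, states that
\begin{equation}\label{eqSt}
L(\lambda_0+p\lambda_1+\cdots+p^r\lambda_r)\cong L(\lambda_0)\otimes L(\lambda_1)^{(1)}\otimes\cdots\otimes L(\lambda_r)^{(r)}
\end{equation}
for restricted weights $\lambda_i$. Here $L(\lambda)$ is the simple module of highest weight $\lambda$. There are finitely many restricted weights.

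\section{Twisting by rational modules}
\label{sectwist}

Far down a congruence tower, tensoring with a fixed rational module has almost no effect on ranks.

\begin{proposition}\label{proptwist}
Let $\Gamma\subset G$, let $w$ be admissible and let $V\neq0$ be a rational $G$-module. For each matrix $A$ over $\Omega[\Gamma]$ there is a constant $C$ such that
\[
\left|\rk_{V\otimes\Omega[\Gamma/\Gamma_j]}(A)-\rk_{\Gamma/\Gamma_j}(A)\right|\le C/j\qquad\text{for all }j\ge1.
\]
\end{proposition}

\begin{proof}
The matrix entries of $V$ are polynomials in the coordinates of $\GL_n$ and $\det^{-1}$. By Lemma~\ref{lemval}(i) we may assume that $K$ contains their coefficients and those of $A$. After scaling, $A$ is an $a\times b$ matrix over $\cO[\Gamma]$.

There is $c_0\ge0$ such that the entries of $V(\gamma)$ have valuation at least $-c_0$ for all $\gamma\in\Gamma$, and those of $V(\gamma)-1$ have valuation at least $j-c_0$ for $\gamma\in\Gamma_j$. So the $\Gamma$-translates of the standard lattice span a lattice $M$. With $c=2c_0$, the group $\Gamma_j$ acts trivially on $M/\pi^{j-c}M$ for $j>c$.

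Take $j>c$ and put $Q=\Gamma/\Gamma_j$. Let $B$ and $B'$ be the matrices over $\cO$ by which $A$ acts for the modules $M\otimes\cO[Q]$ and $\cO[Q]^{\oplus\dim V}$. Modulo $\pi^{j-c}$ both modules are free over the group ring of $Q$, of the same rank. Hence the reductions of $B$ and $B'$ have isomorphic images. It follows that $B$ and $B'$ have equally many elementary divisors $\pi^e$ with $e<j-c$.

It remains to count the non-zero elementary divisors with $e\ge j-c$. Use a fixed basis of $M$ and the basis $Q$ of $\cO[Q]$. Every entry of $B$ or $B'$ is then a sum of elements of a finite subset of $K$ which does not depend on $j$. Choose an effective divisor $D$ of the one-variable function field $K/K_0$ which bounds the poles of this subset. If $B$ has rank $r$, the poles of a non-zero $r\times r$ minor are bounded by $rD$. By the product formula this minor has valuation at most $r\deg D$ at $w$. The exponents of the $r$ non-zero elementary divisors of $B$ therefore add up to at most $r\deg D$. So at most $r\deg D/(j-c)$ of them are $\ge j-c$.

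The same holds for $B'$. Both ranks are at most $a|Q|\dim V$, so the normalised ranks differ by at most $a\deg D/(j-c)$.
\end{proof}

Combining this with Lemma~\ref{lembasic}(iv) gives the upper bound.

\begin{corollary}\label{corupper}
In the situation of Proposition~\ref{proptwist} we have $\rk_{V\otimes\Omega[\Gamma/\Gamma_1]}(A)\le\rk_w(A)$.
\end{corollary}

\section{Generic sequences}
\label{secgen}

\begin{definition}
A sequence $(V_k)$ of non-zero rational $G$-modules is {\em generic} if, for every $D$, the composition factors $L$ of $V_k$ with $d(L)\le D$ have total dimension $o(\dim V_k)$. It has {\em central character} $\chi$ if $Z$ acts on every $V_k$ through $\chi$.
\end{definition}

A sequence of simple modules $L_k$ is generic precisely when $d(L_k)\to\infty$. For Weyl modules it is enough that the highest weight grows.

\begin{lemma}\label{lemWeyl}
Let $(\lambda_k)$ be dominant weights whose components on each $G_a$ tend to infinity in norm. Then the Weyl modules with these highest weights form a generic sequence, and so do their duals.
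\end{lemma}

\begin{proof}
Genericity is preserved by duality and Weyl modules are outer tensor products. So we may assume that $G$ is almost simple, and consider a Weyl module $V$ of highest weight $\lambda$. Put $n_\alpha=\langle\lambda+\rho,\alpha^\vee\rangle$ for positive roots $\alpha$, and $N=\max_\alpha n_\alpha$. The principal specialisation of the Weyl character formula, see Proposition 10.10 in \cite{Kac}, reads
\[
\Big(\sum_\nu\dim V_\nu\,x^{\mathrm{ht}(\lambda-\nu)}\Big)\prod_{\alpha>0}\frac{1-x^{\langle\rho,\alpha^\vee\rangle}}{1-x}\ =\ \prod_{\alpha>0}\frac{1-x^{n_\alpha}}{1-x}.
\]
The product on the left has non-negative coefficients and constant term $1$. Each coefficient on the right is at most $N^{-1}\prod_\alpha n_\alpha$. By the dimension formula, $\dim V_\nu\le C\dim V/N$ for all $\nu$, with $C$ depending only on $G$. This also bounds the multiplicity $[V:L(\nu)]$.

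If $L(\nu)$ occurs in $V$, the coordinates of $\nu$ are at most $N$, so $\nu$ has at most $1+\log_pN$ digits in \eqref{eqSt}. If moreover $\dim L(\nu)\le D$, at most $\log_2D$ of them are non-zero. For fixed $D$ the number of such $\nu$ is therefore bounded by a polynomial in $\log N$. Their total contribution to $\dim V$ is $o(\dim V)$ as $N\to\infty$.
\end{proof}

The next example shows that for simple modules growth of the highest weight does not force convergence.

\begin{example}{\rm
Let $p$ be odd, $G=\SL_2$ and $g\neq1$ unipotent. The modules $L(p^r)$ and $L(2p^r-1)$ have the same central character. The first is two dimensional, and the normalised rank of $g-1$ on it is $1/2$. For $r\ge1$ the second has the tensor factor $L(p-1)$ and so is free over $\Omega[\langle g\rangle]$. The normalised rank of $g-1$ on it is $1-1/p$.}
\end{example}

\section{Lattices in simple modules}
\label{seclat}

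In this section we assume $Z\subset\Gamma\subset G$. We call $K$ {\em large} if it contains the roots of unity of order dividing $|Z|$, and if $G$, its factors and their restricted simple modules are defined over $K$. By \eqref{eqSt} all simple modules are then defined over $K$. We fix a large $K$ and an admissible valuation $w$ of $K$.

Let $\hK$ be the completion of $K$. The closure $\hG$ of $\Gamma$ in $G(\hK)$ is the profinite group $\varprojlim\Gamma/\Gamma_j$, and we write $\hG_j$ for the closure of $\Gamma_j$. Modules defined over $K$ are extended to $\hK$. A {\em lattice} means a $\hG$-stable lattice over the completion of $\cO$. Lattices exist by compactness, and $\hG$ acts on the reduction $M/\pi M$ of a lattice $M$ through a finite quotient.

Let $H$ be an open normal subgroup of $\hG$. A module over $\kappa$ is induced from $H$ if and only if it is a direct sum of $H$-stable subspaces which are permuted freely by $\hG/H$. For a module $Y\neq0$ over $\kappa$ and a filtration of $Y$, consider the proportion of $\dim Y$ taken up by subquotients which are not induced from $H$. We denote the minimum of this proportion over all filtrations by $\delta_H(Y)$.

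\begin{lemma}\label{lemdelta}
We have $\delta_H(Y\otimes Y')\le\delta_H(Y)\delta_H(Y')$ and $\delta_{H\cap H'}(Y\otimes Y')\le\delta_H(Y)+\delta_{H'}(Y')$. If $H'\subset H$, then $\delta_H\le\delta_{H'}$.
\end{lemma}

\begin{proof}
A tensor product is induced from $H$ as soon as one factor is. If the factors are induced from $H$ and $H'$, the product is induced from $H\cap H'$, because $\hG/(H\cap H')$ acts freely on $\hG/H\times\hG/H'$. Applying this to product filtrations gives the first two claims. The third is induction in stages.
\end{proof}

The main step is the following construction.

\begin{lemma}\label{lemblock}
Let $U\neq0$ be a rational $G$-module defined over $K$. Assume that $H$ contains all elements of $\hG$ which act on $U$ by scalars. Then there are integers $m\ge0$ and $s\ge1$ with the following property. Whenever $r_1>\dots>r_m\ge0$ satisfy $r_i-r_{i+1}\ge s$, the module
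\[T=U^{(r_1)}\otimes\cdots\otimes U^{(r_m)}\]
has a lattice $M$ with $\delta_H(M/\pi M)\le 1-(\dim U)^{-m}$.
\end{lemma}

\begin{proof}
By a matrix coefficient of $U$ we mean a function $g\mapsto\ell(gu)$ on $\hG$, with a vector $u$ and a linear form $\ell$ over $\hK$. Suppose $gH\neq g'H$. Then $g^{-1}g'$ is not a scalar on $U$, so $gu$ and $g'u$ are linearly independent for some $u$. Hence there is a matrix coefficient $c$ with $c(g)\neq0=c(g')$. The inequality $w(c(g))<w(c(g'))$ persists near $(g,g')$, and the set of pairs lying in different cosets is compact. So there are matrix coefficients $c_1,\dots,c_m$ such that
\begin{equation}\label{eqsep}
w(c_i(g))=w(c_i(g'))\ \text{ for all }i\quad\Rightarrow\quad gH=g'H.
\end{equation}

Put $X_0=\hG$, and let $X_i$ be the set of points of $X_{i-1}$ at which $w(c_i)$ takes its minimum on $X_{i-1}$. These sets are compact and non-empty. By \eqref{eqsep}, $X_m$ lies in one coset of $H$. If $c_i$ vanishes on $X_{i-1}$, then $X_i=X_{i-1}$, and we delete $c_i$ from the list. After renumbering and scaling, we may thus assume
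\[
w(c_i)=0\ \text{ on }X_i\qquad\text{and}\qquad w(c_i)\ge1\ \text{ on }X_{i-1}\setminus X_i .
\]
Choose $b\ge0$ with $w(c_i)\ge-b$ on $\hG$ for all $i$, and choose $s$ with $p^s>bm$.

Given $r_1,\dots,r_m$ as in the statement, consider
\[c=\prod_{i=1}^m c_i^{\,p^{r_i}}.\]
This is a matrix coefficient $g\mapsto\ell(gu)$ of $T$. It has valuation $0$ on $X_m$. For $g\in X_{i-1}\setminus X_i$ the first $i-1$ factors are units, so
\[
w(c(g))\ \ge\ p^{r_i}-b\sum_{h>i}p^{r_h}\ \ge\ p^{r_i}(1-bmp^{-s})\ >\ 0.
\]
Thus $c$ has integral values, and its reduction is non-zero and supported on a single coset of $H$.

Define a map $\Phi$ from $T$ to functions on $\hG$ by $\Phi(x)(g)=\ell(gx)$. It is equivariant for right translation. The functions in $\Phi(T)$ with integral values form a lattice $M'$, and $M'/\pi M'$ embeds into the space of functions $\hG\to\kappa$. Let $Y\subset M'/\pi M'$ be spanned by the elements which are supported on a single coset of $H$. Then $Y$ is a submodule induced from $H$. It is non-zero because it contains the reduction of $c=\Phi(u)$.

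Finally, take a lattice in $T$ which $\Phi$ maps into $M'$, and add to it the span of the $\hG$-orbits of lifts of a basis of $M'$. The result is a lattice $M$ with $\Phi(M)=M'$. So $Y$ is a subquotient of $M/\pi M$, which has dimension $(\dim U)^m$.
\end{proof}

\begin{proposition}\label{propinduced}
For all $j\ge1$ and $\varepsilon>0$ there is $D$ such that every simple $G$-module $L$ with $d(L)>D$ has a lattice $M$ with $\delta_{Z\hG_j}(M/\pi M)\le\varepsilon$.
\end{proposition}

\begin{proof}
Let $N_a$ be the closed normal subgroup of elements of $\hG$ whose component in $G_a$ is central. We have $\bigcap_aN_a=Z$. By compactness there is $i$ such that the open normal subgroups $H_a=N_a\hG_i$ satisfy $\bigcap_aH_a\subset Z\hG_j$.

Let $U$ be a non-trivial restricted simple $G_a$-module. The elements of $G_a$ acting on $U$ by scalars form a proper closed normal subgroup and are therefore central. So Lemma~\ref{lemblock} applies to $U$ and $H_a$ and gives integers $m$ and $s$. Let $\eta>0$ be the minimum of $(\dim U)^{-m}$ over the finitely many pairs $(a,U)$, and choose $h$ with $l(1-\eta)^h\le\varepsilon$.

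If $\dim L_a$ is large enough, some such $U$ occurs in the factorisation \eqref{eqSt} of $L_a$ with at least $smh$ different twists. Keeping every $s$-th of them, we obtain $h$ disjoint groups of factors of the form considered in Lemma~\ref{lemblock}. On these we use the lattices of that lemma, and on the remaining factors arbitrary lattices. By Lemma~\ref{lemdelta} the resulting lattice $M_a\subset L_a$ satisfies $\delta_{H_a}(M_a/\pi M_a)\le(1-\eta)^h$. The same lemma shows that $M=M_1\otimes\cdots\otimes M_l$ has the required property.
\end{proof}

Since $\Gamma_1$ is residually a finite $p$-group, $Z\cap\Gamma_1$ is trivial. A character $\chi$ of $Z$ therefore extends to $Z\Gamma_j$, trivially on $\Gamma_j$. Over a field $F$ containing its values we put $P_j(\chi)=\Ind_{Z\Gamma_j}^{\Gamma}\chi\cong e_\chi F[\Gamma/\Gamma_j]$ and
\begin{equation}\label{eqchi}
\rk^\chi_w(A)=\lim_{j\to\infty}\rk_{P_j(\chi)}(A)=|Z|\,\rk_w(e_\chi A).
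\end{equation}
The mean of $\rk_w^\chi(A)$ over all $\chi$ is $\rk_w(A)$.

\begin{corollary}\label{corlower}
Let $(V_k)$ be a generic sequence with central character $\chi$. For every matrix $A$ over $\cO[\Gamma]$ we have
\[
\liminf_{k\to\infty}\,\rk_{V_k}(A)\ \ge\ |Z|\,\rk_w(\ol{e_\chi A}),
\]
where the bar denotes reduction of the coefficients modulo $\pi$.
\end{corollary}

\begin{proof}
Fix $j$ and $\varepsilon$, and let $L$ and $M$ be as in Proposition~\ref{propinduced}, with $Z$ acting on $L$ by $\chi$. Consider a subquotient $\Ind_{Z\Gamma_j}^\Gamma Y$ of $M/\pi M$. The group $\Gamma_j$ acts on $Y$ through a finite $p$-group, and $Z$ acts by the reduction $\ol\chi$ of $\chi$. Hence this subquotient is filtered by copies of $P_j(\ol\chi)$. Lemma~\ref{lembasic}(i) and (ii) give
\[
\rk_L(A)\ \ge\ (1-\varepsilon)\rk_{P_j(\ol\chi)}(\ol A).
\]
By genericity, such modules $L$ account for all but $o(\dim V_k)$ of the dimension of $V_k$. So by Lemma~\ref{lembasic}(i) the right hand side is also a lower bound for $\liminf\rk_{V_k}(A)$. Now let $\varepsilon\to0$ and $j\to\infty$.
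\end{proof}

The upper bound of Section~\ref{sectwist} turns a lower bound which holds for all matrices into convergence.

\begin{lemma}\label{lemtwosided}
Let $F$ be an algebraically closed subfield of $\Omega$, and let $(V_k)$ be non-zero rational $G$-modules. Suppose that $\liminf\rk_{V_k}(A)\ge\rk_w^\chi(A)$ for all matrices $A$ over $F[\Gamma]$. Then $\rk_{V_k}(A)$ converges to $\rk^\chi_w(A)$ for all these matrices.
\end{lemma}

\begin{proof}
Put $Q=\Gamma/\Gamma_1$. List the composition factors $S_1,\dots,S_h$ of $F[Q]$ with multiplicities, with $S_1$ trivial. Let $\theta_i$ be the character by which $Z$ acts on $S_i$, and put $x_i=\dim S_i/|Q|$. Corollary~\ref{corupper} and Lemma~\ref{lembasic}(i) yield
\begin{equation}\label{eqavg}
\sum_i x_i\,\rk_{S_i\otimes V_k}(A)\ \le\ \rk_w(A)\qquad\text{for all }k.
\end{equation}
The module $S_i\otimes P_j(\chi)$ is a direct sum of copies of $P_j(\chi\theta_i)$. The assumption for $A\otimes S_i$, together with \eqref{eqtensor}, therefore gives
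\begin{equation}\label{eqeach}
\liminf_{k\to\infty}\,\rk_{S_i\otimes V_k}(A)\ \ge\ \rk_w^{\chi\theta_i}(A).
\end{equation}
As $Z$ embeds into $Q$, the $x_i$ with $\theta_i$ equal to a given character add up to $1/|Z|$. Hence $\sum_ix_i\rk_w^{\chi\theta_i}(A)=\rk_w(A)$. Comparison with \eqref{eqavg} shows that each sequence in \eqref{eqeach} converges to its lower bound. The case $i=1$ is the claim.
\end{proof}

\section{Ranks along congruence towers}
\label{sectower}

If $\Gamma\subset\GL_n(R)$ and $J$ is an ideal of $R$, we write $\Gamma(J)$ for the kernel of $\Gamma\to\GL_n(R/J)$.

\begin{theorem}\label{thmtower}
Let $F$ be a field of characteristic $p$. There is a function $\rk_\infty$ on matrices over the group algebra $F[\GL_n(\Omega)]$ with the following property. Let $R\subset\Omega$ be a finitely generated subring, $J$ a proper ideal of finite index in $R$, and $\Gamma\subset\GL_n(R)$ a finitely generated group. For every matrix $A$ over $F[\Gamma]$, the sequence $\rk_{\Gamma/\Gamma(J^j)}(A)$ is non-decreasing and
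\[
\lim_{j\to\infty}\rk_{\Gamma/\Gamma(J^j)}(A)=\rk_\infty(A).
\]
Moreover, $\rk_w(A)=\rk_\infty(A)$ for every valuation $w$ which is admissible for $\Gamma$.
\end{theorem}

We treat the towers defined by valuations first.

\begin{lemma}\label{lemindep}
Let $\Gamma\subset\GL_n(\Omega)$ be finitely generated and $A$ a matrix over $F[\Gamma]$. Then $\rk_w(A)$ does not depend on the admissible valuation $w$.
\end{lemma}

\begin{proof}
Let $m>n$ be a power of $p$. Embed $\GL_n$ into $G=\SL_m$ by $g\mapsto\mathrm{diag}(g,\det g^{-1},1,\dots,1)$. This changes neither admissibility nor the groups $\Gamma_j(w)$, and now $Z$ is trivial. Fix simple $G$-modules $V_k$ with $\dim V_k\to\infty$.

Assume first that $F$ is the algebraic closure of $\mF_p$ in $\Omega$. Given $A$ and $w$, we may assume by Lemma~\ref{lemval}(i) that $K$ is large and contains the coefficients of $A$. These generate a finite field, on which reduction modulo $\pi$ is injective. So Corollary~\ref{corlower} gives $\liminf\rk_{V_k}(A)\ge\rk_w(A)$. This holds for all $A$ over $F[\Gamma]$, and Lemma~\ref{lemtwosided} yields
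\[\rk_w(A)=\lim_{k\to\infty}\rk_{V_k}(A).\]
The right hand side does not involve $w$. In particular the lemma holds over all finite fields.

For general $F$, let $S\subset F$ be the ring generated by the coefficients of $A$. For a maximal ideal $\fn$ of $S$, let $A_\fn$ be the reduction of $A$ to the finite field $S/\fn$. A non-zero element of $S$ lies outside some maximal ideal, so $\rk_{\Gamma/\Gamma_j}(A)=\max_\fn\rk_{\Gamma/\Gamma_j}(A_\fn)$ for each $j$. Interchanging two suprema gives $\rk_w(A)=\sup_\fn\rk_w(A_\fn)$, which is independent of $w$ by the first case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmtower}]
For a matrix $A$ we choose a finitely generated group $\Gamma$ containing its support and an admissible $w$, and we set $\rk_\infty(A)=\rk_w(A)$. By Lemma~\ref{lemindep} the choice of $w$ is irrelevant. So is the choice of $\Gamma$. Indeed, a valuation admissible for $\Gamma'\supset\Gamma$ is admissible for $\Gamma$, and $F[\Gamma'/\Gamma'_j]$ is free over $F[\Gamma/\Gamma_j]$.

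Let $E=F[\Gamma/\Gamma_j(w)]$ for any admissible $w$ and any $j$. Computing $\rk_\infty$ with this $w$ and using Lemma~\ref{lembasic}(iii), we find
\begin{equation}\label{eqabsorb}
\rk_\infty(B\otimes E)=\dim E\cdot\rk_\infty(B)
\end{equation}
for every matrix $B$ over $F[\Gamma]$.

Now consider $R$ and $J$. If $R$ is finite, then $J=0$, the group $\Gamma$ is finite and the claim is clear. Assume that $R$ is infinite. The groups $\Gamma(J^j)$ form a $p$-tower, which gives monotonicity.

We use two facts on finitely generated domains over a field, see Chapters 9 and 10 in \cite{HS}. First, there are divisorial valuations $w_1,\dots,w_s$ of the fraction field of $R$, the Rees valuations of $J$, which are non-negative on $R$ and positive on $J$, and for which the integral closure of each power $J^j$ is
\[\{f\in R\,|\,w_a(f)\ge j\,w_a(J)\text{ for all }a\}.\]
Second, there is $c$ such that the integral closure of $J^{j+c}$ lies in $J^j$ for all $j$.

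Each $w_a$ is centred at a prime containing $J$, hence at a maximal ideal. So it is admissible by Lemma~\ref{lemval}(ii). By the two facts, the tower $\Gamma(J^j)$ is cofinal with the $p$-tower $\bigcap_a\Gamma_j(w_a)$.

Put $E_a=F[\Gamma/\Gamma_{j_a}(w_a)]$ and $f(j_1,\dots,j_s)=\rk_{E_1\otimes\cdots\otimes E_s}(A)$. The tensor product is free over the group algebra of $\Gamma/\bigcap_a\Gamma_{j_a}(w_a)$, so the limit we want is that of $f(j,\dots,j)$. By Lemma~\ref{lembasic}(iv), $f$ is non-decreasing in each variable, and this limit is the supremum of $f$. For fixed $j_2,\dots,j_s$ we have
\[
\sup_{j_1}f(j_1,\dots,j_s)=\frac{\rk_\infty(A\otimes E_2\otimes\cdots\otimes E_s)}{\dim E_2\cdots\dim E_s}.
\]
By repeated use of \eqref{eqabsorb} this equals $\rk_\infty(A)$.
\end{proof}

\begin{remark}{\rm
The theorem gives $\rk_{\Gamma/\Gamma(J)}(A)\le\rk_\infty(A)$ for every $J$. We do not know whether the left hand side tends to $\rk_\infty(A)$ when $J$ runs through distinct maximal ideals, even for $R=\mF_p[t]$.}
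\end{remark}

\section{Ranks on rational modules}
\label{secweight}

\begin{theorem}\label{thmweight}
Let $G\subset\GL_n(\Omega)$ be a simply connected semisimple group, and $(V_k)$ a generic sequence of $G$-modules with central character $\chi$. For every matrix $A$ over the abstract group algebra $\Omega[G]$ we have
\[
\lim_{k\to\infty}\rk_{V_k}(A)=|Z|\,\rk_\infty(e_\chi A).
\]
This applies in particular to simple modules with $d(V_k)\to\infty$ and to the modules of Lemma~\ref{lemWeyl}.
\end{theorem}

Corollary~\ref{corlower} only sees the reduction of $A$, which may have smaller rank than $A$. By Theorem~\ref{thmtower} we are free to choose a valuation at which this loss is small.

\begin{proof}
Let $\Gamma\subset G$ be any finitely generated subgroup containing $Z$. By \eqref{eqchi} and Lemma~\ref{lemtwosided} it suffices to prove
\[\liminf_{k\to\infty}\,\rk_{V_k}(A)\ \ge\ |Z|\rk_\infty(B),\qquad\text{where }B=e_\chi A,\]
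for every matrix $A$ over $\Omega[\Gamma]$.

Choose a finitely generated ring $S\subset\Omega$ which contains the coefficients of $A$ and the values of $\chi$, such that $\Gamma\subset\GL_n(S)$ and the fraction field $K$ of $S$ is infinite and large. Fix an admissible valuation $w_0$ and $\varepsilon>0$. For $j$ large, the group $N=\Gamma_j(w_0)$ satisfies $\rk_{\Gamma/N}(B)>\rk_\infty(B)-\varepsilon$.

The regular locus of $\operatorname{Spec}S$ is open and dense, and so is the locus where a given non-zero minor does not vanish. Hence there is a regular maximal ideal $\fn$ for which the reduction $B_\fn$ satisfies $\rk_{\Gamma/N}(B_\fn)=\rk_{\Gamma/N}(B)$. Let $w$ be the order of vanishing at $\fn$. It is admissible, and the reduction of $B$ at $w$ is $B_\fn$. By Theorem~\ref{thmtower},
\[
\rk_w(B_\fn)=\rk_{w_0}(B_\fn)\ \ge\ \rk_{\Gamma/N}(B_\fn)\ >\ \rk_\infty(B)-\varepsilon.
\]
Corollary~\ref{corlower} for $w$ now gives the claim, since $\varepsilon$ is arbitrary.
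\end{proof}

We translate both theorems into statements on cohomology. The notation $\beta_i(\Gamma)$ refers to $\Gamma$ together with its embedding in $\GL_n(\Omega)$.

\begin{corollary}\label{corcoh}
Let $\Gamma\subset\GL_n(\Omega)$ be of type $FP_{i+1}$ over $\mF_p$. There is a number $\beta_i(\Gamma)$ with the following properties.

(i) For all $R$ and $J$ as in Theorem~\ref{thmtower}, the sequence
\[\frac{\dim H^i(\Gamma(J^j),\mF_p)}{[\Gamma:\Gamma(J^j)]}\]
is non-increasing and converges to $\beta_i(\Gamma)$. The same holds for the towers $\Gamma_j(w)$.

(ii) If $\Gamma\subset G$ and $(V_k)$ is generic with central character $\chi$, then $\dim H^i(\Gamma,V_k)/\dim V_k$ converges to a number $\beta_i^\chi(\Gamma)$ which does not depend on the sequence. The mean of $\beta_i^\chi(\Gamma)$ over all characters $\chi$ of $Z$ is $\beta_i(\Gamma)$.
\end{corollary}

\begin{proof}
A free resolution which is finitely generated up to degree $i+1$ gives an integer $n_i$ and matrices $A,A'$ over $\mF_p[\Gamma]$ such that
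\begin{equation}\label{eqcoh}
\dim H^i(\Gamma,V)/\dim V=n_i-\rk_V(A)-\rk_V(A')
\end{equation}
for all $V$. Put $\beta_i(\Gamma)=n_i-\rk_\infty(A)-\rk_\infty(A')$. Part (i) follows from Theorem~\ref{thmtower} and Shapiro's lemma, and part (ii) from Theorem~\ref{thmweight}.
\end{proof}

\section{Betti numbers of cocompact lattices in $\SL_n$}
\label{secSL}

In this section $\mK=\mF_q((t))$, the field $\Omega$ is an algebraic closure of $\mK$, and $G=\SL_n$ with $n\ge2$. We write $e(\Gamma)$ for the rational Euler characteristic.

\begin{theorem}\label{thmSL}
Let $\Gamma$ be a discrete cocompact subgroup of $\SL_n(\mK)$. Then
\[\beta_i(\Gamma)=0\ \text{ for }i\neq n-1\qquad\text{and}\qquad\beta_{n-1}(\Gamma)=|e(\Gamma)|.\]
For a generic sequence $(V_k)$ with a central character and $i\neq n-1$ we have $\dim H^i(\Gamma,V_k)=o(\dim V_k)$.
\end{theorem}

Proposition~\ref{proptwist} allows us to replace trivial coefficients by the natural module, whose cohomology can be studied locally on the building. The local statement is essentially due to Lusztig, see Chapter 1 in \cite{Lus}. We include a short proof.

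Let $W$ be an $n$-dimensional space over $\mF_q$. Let $D^i(W)$ be the direct sum of the spaces $W/U_i$ over all flags $0=U_0\subsetneq U_1\subsetneq\cdots\subsetneq U_i\subsetneq W$. The simplicial coboundary and the natural projections make $D^\bullet(W)$ into a complex.

\begin{lemma}\label{lemlocal}
We have $H^i(D^\bullet(W))=0$ for $i<n-1$.
\end{lemma}

\begin{proof}
Choose a basis $v_1,\dots,v_n$ and let $W_h$ be the span of $v_1,\dots,v_h$. Filter the complex by the images of the $W_h$. The $h$-th subquotient is the augmented cochain complex, shifted by one, of the poset
\[P_h=\{U\neq0\,|\,v_h\notin U+W_{h-1}\}.\]
For $h>1$ the inclusions $U\subset U+W_{h-1}\supset W_{h-1}$ show that $P_h$ is contractible.

For $h=1$, send $U$ to the set of linear forms which vanish on $U$ and take the value $1$ on $v_1$. This identifies the opposite of $P_1$ with the poset of non-empty proper affine subspaces of an affine space of dimension $n-1$. By the crosscut theorem, see Theorem 10.8 in \cite{Bj}, this poset is homotopy equivalent to the simplicial complex of sets of points which do not span the affine space. Every set of at most $n-1$ points is a face of that complex. So its reduced cohomology vanishes below degree $n-2$.
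\end{proof}

The next argument uses coefficient systems of lattices on the building, a technique found for example in \cite{GK}.

\begin{lemma}\label{lemnatural}
If $\Lambda\subset\SL_n(\mK)$ is discrete, cocompact and torsion-free, then $H^i(\Lambda,\mK^n)=0$ for $i<n-1$.
\end{lemma}

\begin{proof}
The group $\Lambda$ acts freely on the Bruhat--Tits building, preserving types and with finitely many orbits of simplices. Its cohomology is computed by the finite dimensional complex $C$ of equivariant cochains with values in $\mK^n$.

A simplex $\sigma$ is a chain of $\mF_q[[t]]$-lattices in $\mK^n$ which is closed under homotheties. Define the volume of a lattice to be its relative length with respect to $\mF_q[[t]]^n$, so that larger lattices have larger volume. Volumes are preserved by $\SL_n(\mK)$. For $a\in\mZ$, let $M_a(\sigma)$ be the largest member of $\sigma$ of volume at most $a$. It grows with $\sigma$, so the cochains $c$ with $c(\sigma)\in M_a(\sigma)$ for all $\sigma$ form a subcomplex $C_a$. This is an $\mF_q[[t]]$-lattice in $C$, and $C_{a-n}=tC_a$.

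The quotient $M_a(\sigma)/M_{a-1}(\sigma)$ is zero unless $\sigma$ contains a lattice $M$ of volume $a$. The $i$-simplices containing $M$ correspond to flags $U_1\subsetneq\cdots\subsetneq U_i$ of non-zero proper subspaces of $M/tM$, and for these the quotient is $(M/tM)/U_i$. Hence $C_a/C_{a-1}$ is the direct sum of the complexes $D^\bullet(M/tM)$ over the $\Lambda$-orbits of lattices $M$ of volume $a$.

By Lemma~\ref{lemlocal}, $H^i(C_0/tC_0)=0$ for $i<n-1$. Nakayama's lemma gives $H^i(C_0)=0$, and therefore $H^i(C)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSL}]
The group $\Gamma$ acts properly and cocompactly on the building. So it is of type $FP_\infty$ and has finitely many conjugacy classes of torsion elements. Fix an admissible valuation. For large $j$ the group $\Gamma_j$ is then torsion-free, and has a finite classifying space of dimension $n-1$. This gives $\beta_i(\Gamma)=0$ for $i>n-1$.

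For $i<n-1$ and large $j$, Lemma~\ref{lemnatural} and Shapiro's lemma give $H^i(\Gamma,\Omega^n\otimes\Omega[\Gamma/\Gamma_j])=0$. By \eqref{eqcoh} and Proposition~\ref{proptwist},
\[
\dim H^i(\Gamma_j,\mF_p)=O\left([\Gamma:\Gamma_j]/j\right),
\]
so $\beta_i(\Gamma)=0$. The value of $\beta_{n-1}(\Gamma)$ follows from $e(\Gamma_j)=[\Gamma:\Gamma_j]\,e(\Gamma)$. Finally, for $i\neq n-1$ the numbers $\beta_i^\chi(\Gamma)$ of Corollary~\ref{corcoh} are non-negative with mean zero, so they all vanish.
\end{proof}

\end{document}
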